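\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\GH}{\Gamma\backslash\mathbb H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diag}{diag}

\title[Effective QUE for weight 1/2 Eisenstein series]{Large deviations and effective quantum unique ergodicity for weight 1/2 Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an asymptotic formula for the mass of the weight $1/2$ Eisenstein series for $\Gamma_0(4)$ on a compact set, with main term of size $\log t$ and error $O(\sqrt{\log t}\,(\log\log t)^2)$. No subconvexity hypothesis is made. The exponent $1/2$ uses the recent zero-free half-plane for the Riemann zeta function. With the Vinogradov--Korobov region the same proof gives the exponent $2/3+\varepsilon$.
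\end{abstract}
\maketitle

\section{Introduction}

Quantum unique ergodicity (QUE) asks whether the mass of a Laplace eigenfunction spreads out evenly as the eigenvalue grows, and how fast. For the weight $0$ Eisenstein series on the modular surface, equidistribution is due to Luo and Sarnak \cite{LS}, and Young \cite{Yo} gave an expansion with a power saving. For Hecke--Maa{\ss} cusp forms it is due to Lindenstrauss \cite{Li} and Soundararajan \cite{So}. There a rate was found recently by Huang \cite{Hu}, Thorner \cite{Th} and Zenz \cite{Ze}; Huang saves $(\log t)^{-1/50}$, where $t$ is the spectral parameter. These quantitative results all use the multiplicativity of the Fourier coefficients.

We consider the weight $1/2$ Eisenstein series
\[
E(z)=E(z,1/2+it,1/2)
\]
at the cusp $\infty$ of $\Gamma=\Gamma_0(4)$, normalized as in \cite{PRR}. Its Fourier coefficients are values of quadratic Dirichlet $L$-functions, and are not multiplicative. Write $d\mu=y^{-2}dx\,dy$. Petridis, Raulf and Risager \cite{PRR} proved that
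\begin{equation}\label{PRR}
\int_A|E|^2\,d\mu\sim\frac{4\vol(A)}{\vol(\GH)}\log|t|,\qquad |t|\to\infty,
\end{equation}
for compact Jordan measurable $A$, provided that certain double Dirichlet series $Z(s,w,\chi,\chi')$ satisfy a subconvex bound. Under that hypothesis they record the error term $O(\log|t|/\log\log|t|)$. Lester and Radziwi\l\l\ \cite{LR} proved QUE for cusp forms of half-integral weight on the generalized Riemann hypothesis (GRH), and note that their proof saves a small power of the logarithm. They also observe that the hypothesis of \cite{PRR} seems to be open even on GRH, and that ergodic methods might apply in half-integral weight.

We prove \eqref{PRR} without the hypothesis, with an error term that is essentially the square root of the main term.

\begin{theorem}\label{main}
Let $A\subset\GH$ be compact with piecewise smooth boundary. Then, as $|t|\to\infty$,
\[
\int_A|E(z,1/2+it,1/2)|^2\,d\mu(z)=\frac{4\vol(A)}{\vol(\GH)}\log|t|+O_A\Big(\sqrt{\log|t|}\,(\log\log|t|)^2\Big).
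\]
\end{theorem}

This follows from a uniform statement, which also shows what we need to know about the zeta function. Put $\hgt(z)=\max_{\gamma\in\SL_2(\Z)}\Im(\gamma z)$.

\begin{theorem}\label{uniform}
Let $D\ge1$ and let $|t|$ be large in terms of $D$. Let $V\ge2$ be such that
\begin{equation}\label{zerofree}
\zeta(s)\ne0\quad\text{for }\Re(s)>1-1/V,\quad|\Im(s)|\le5|t|.
\end{equation}
Let $\psi$ be a smooth real function on $\GH$, supported in $\hgt\le(\log|t|)^D$, with $|\psi|\le1$ and $|\nabla\psi|\le(\log|t|)^D$. Then
\begin{multline*}
\int_{\GH}\psi|E|^2\,d\mu=\frac{4\log|t|}{\vol(\GH)}\int_{\GH}\psi\,d\mu\\
+O_D\Big(\big(\sqrt{\log|t|}+V\log\log|t|\big)(\log\log|t|)^2\Big).
\end{multline*}
\end{theorem}

\begin{remark}
By the preprint \cite{OAI}, $\zeta(s)\ne0$ for $\Re(s)>7/8$, so we may take $V=8$; see \cite{Ji} for another zero-free half-plane. This is used only to pass from Theorem \ref{uniform} to Theorem \ref{main}. The Vinogradov--Korobov region \cite[Ch.~VI]{Ti} allows $V\asymp(\log|t|)^{2/3}(\log\log|t|)^{1/3}$. It already gives Theorem \ref{main} with the error $O((\log|t|)^{2/3}(\log\log|t|)^{10/3})$.
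\end{remark}

\begin{remark}\label{balls}
The implied constant in Theorem \ref{main} is uniform for geodesic balls in a fixed compact set. Hence \eqref{PRR} holds on shrinking balls of radius at least $(\log|t|)^{-1/4+\varepsilon}$.
\end{remark}

\begin{remark}
As in weight $0$, one expects an expansion with lower order terms and an error $O(|t|^{-\delta})$. We do not prove this, and we do not prove subconvexity for $Z(s,w,\chi,\chi')$. The exponent $1/2$ is the limit of our method: we integrate the test function along geodesics of length $n\asymp\log|t|$, and such an integral typically has size $\sqrt n$.
\end{remark}

\begin{remark}
Several ingredients are adapted from earlier work. The microlocal lift is that of Zelditch \cite{Z87}, in the form used by Wolpert \cite{Wo}. Averaging over a logarithmic time goes back to Zelditch \cite{Z94}. Comparing the mass of a set with that of its Hecke neighbors is the idea of Bourgain and Lindenstrauss \cite{BL}; see also \cite{BrL}. Lemma \ref{cusp} is a simple variant of Soundararajan's argument \cite{So}. The appendix follows Linnik's large sieve method, as extended by Duke and Kowalski \cite{DK}. We do not use measure rigidity.
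\end{remark}

\begin{remark}
The paper is organized as follows. Let $S$ be the integral of a test function of mean zero along geodesics of length $n$. We must show that the lift of $E$ has little mass where $|S|$ is much larger than $\sqrt n$. In Section \ref{sec:geodesics} we study the set $\mathcal B$ of points that have $\sqrt n$ Hecke neighbors with $|S|$ large. We show that a function has very little mass on $\mathcal B$ if it varies slowly along geodesics and its Casimir spectrum lies in a short window. In Section \ref{sec:hecke} we show that a nonnegative function satisfying suitable Hecke inequalities is controlled by few such windows. In Section \ref{sec:eisenstein} we verify these inequalities for the \emph{absolute value} of the lift of $E$. Section \ref{sec:limits} completes the proofs, and the appendix counts the windows.
\end{remark}

\section{Averages along geodesics}\label{sec:geodesics}

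\subsection{Notation}
We take $t>0$. For $t<0$ one replaces $t$ by $|t|$ in all estimates of size. Implied constants may depend on $D$, and $t$ is large in terms of $D$. We put
\[
n=\lfloor\tfrac1{10}\log t\rfloor,\qquad m=\lfloor\sqrt n\rfloor,\qquad Q=n^3.
\]
Let $G=\SL_2(\R)$. We give $X=\Gamma\backslash G$ its invariant probability measure, write $\|\cdot\|$ for the norm of $L^2(X)$, and put $(\varrho(g)f)(x)=f(xg)$. The subgroups
\[
a_r=\begin{pmatrix}e^{-r/2}&0\\0&e^{r/2}\end{pmatrix},\qquad u^+_\tau=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad u^-_\tau=\begin{pmatrix}1&0\\\tau&1\end{pmatrix}
\]
define derivatives $H,U^+,U^-$ through $\varrho$. We write $\nabla=(H,U^+,U^-)$. We have
\begin{equation}\label{comm}
U^\pm\varrho(a_r)=e^{\pm r}\varrho(a_r)U^\pm,\qquad U^-\varrho(u^+_\tau)=\varrho(u^+_\tau)(U^-+2\tau H-\tau^2U^+),
\end{equation}
and the Casimir operator is
\begin{equation}\label{casimir}
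\Omega=H^2-H+U^-U^+=H^2+H+U^+U^-.
\end{equation}

For odd $\ell\geq 1$ let $\mathcal M_\ell$ be the set of $\gamma\in\SL_2(\Q)$ for which $\ell\gamma$ is a primitive integral matrix with lower left entry divisible by $4$. It equals $\Gamma\diag(\ell,1/\ell)\Gamma$ and consists of $\ell^2\prod_{p\mid\ell}(1+1/p)$ cosets. The Hecke operator
\[
T_\ell f(g)=\frac1\ell\sum_{\gamma\in\Gamma\backslash\mathcal M_\ell}f(\gamma g)
\]
is self-adjoint on $L^2(X)$ and commutes with $\varrho$. On functions of mean zero its norm is $O(\ell^{1/2})$, by \cite[Appendix 2]{Kim}. For an odd prime $q$,
\begin{equation}\label{Tsquare}
T_q^2=T_{q^2}+(1-1/q)T_q+(1+1/q).
\end{equation}
We put $\hgt(g)=\hgt(gi)$. For $\gamma\in\mathcal M_\ell$ and $h\in G$, the heights of $g$ and $\gamma gh$ differ by a factor at most $\ell^2\|h\|_{\mathrm{op}}^2$. Finally, let
\[
\mathcal M=\bigcup_{\substack{Q\le q\le2Q\\ q\text{ prime}}}(\mathcal M_q\cup\mathcal M_{q^2}),\qquad\text{so that}\quad|\Gamma\backslash\mathcal M|\le Q^6.
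\]

In Sections \ref{sec:geodesics}--\ref{sec:eisenstein}, $\psi$ is a smooth real function on $\GH$, viewed on $X$, with
\begin{equation}\label{admissible}
\int_X\psi=0,\qquad|\psi|\le1,\qquad|\nabla\psi|\le n^D,\qquad\psi=0\text{ for }\hgt>n^D.
\end{equation}
We define
\[
S(x)=\int_0^n\psi(xa_r)\,dr .
\]
We let $\mathcal B(\Lambda)$ be the set of $\Gamma g\in X$ such that $|S(\gamma g)|>\Lambda$ for at least $m$ cosets $\gamma\in\Gamma\backslash\mathcal M$.

\subsection{Large deviations on horocycles}
We start with a standard application of Margulis' thickening argument, cf.\ \cite{KM}.

\begin{lemma}\label{horocycle}
Let $f$ be a smooth function on $\Gamma(N)\backslash G$ with mean $\langle f\rangle$ and $|f|+|\nabla f|\le1$. For $g\in G$ and $r\ge0$,
\[
\int_0^1f(gu^+_\tau a_r)\,d\tau=\langle f\rangle+O\big(N^3\hgt(g)e^{-r/20}\big).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=e^{-r/20}$. Choose a smooth product probability measure $\omega(h)dh$ in the coordinates $h=u^+_\tau a_{r'}u^-_\sigma$, supported in $|r'|,|\sigma|\le\epsilon$, $|\tau|\le 2$. We take the density of $\tau$ within $O(\epsilon)$ of $1_{[0,1]}$ in $L^1$, and can arrange $|\omega|+|\nabla\omega|\ll\epsilon^{-3}$. Since $ha_r=u^+_\tau a_ra_{r'}u^-_{\sigma e^{-r}}$, the integral in question is $\int_Gf(gha_r)\omega(h)dh+O(\epsilon)$.

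This is a matrix coefficient of $f$ and the periodization of $\omega(g^{-1}\,\cdot)$. The periodization has $O(\hgt(g))$ nonzero terms at each point, and the quotient has volume $O(N^3)$. By Selberg's bound $\lambda_1\ge3/16$ and \cite{CHH}, matrix coefficients of functions of mean zero are $O(e^{-r/5})$ times the product of their first order Sobolev norms, uniformly in $N$. So the error is $O(\epsilon+N^3\hgt(g)\epsilon^{-3}e^{-r/5})$.
\end{proof}

By a \emph{signed average} we mean a function on $G$ of the form
\[
\Psi(g)=\frac1m\sum_{i=1}^m\pm\psi(\gamma_ig),
\]
where $\gamma_1,\dots,\gamma_m\in\Gamma\backslash\mathcal M$ are distinct. The level of $\Psi$ may be huge, but its first two moments involve only small levels. This suffices for a martingale inequality of Bernstein type, cf.\ \cite{Fr}.

\begin{proposition}\label{deviation}
There is a constant $C_0=C_0(D)\geq 1$ with the following property. For every signed average $\Psi$, every $g\in G$, $0\le T\le n$, $\Theta\ge8\sqrt n$, and either sign, the set of $\tau\in[0,1]$ with
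\[
\Big|\int_0^T\Psi(gu^\pm_\tau a_{\pm r})\,dr\Big|>C_0\Theta\log n
\]
has measure $O(e^{-\Theta/2})$.
\end{proposition}

\begin{proof}
Conjugation by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ reduces us to the upper sign, as $\Psi$ is right $\mathrm{SO}(2)$-invariant. Let $b=C_1\log n$, where $C_1$ is a large integer depending on $D$. Regard $\tau$ as uniformly distributed in $[0,1)$. Let $\mathcal F_k$ be generated by the intervals $[ie^{-kb},(i+1)e^{-kb})$, let $\tau_k$ be the left endpoint of the interval containing $\tau$, and put $g_k=gu^+_{\tau_k}a_{kb}$. Then
\[
gu^+_\tau a_{kb+r}=g_ku^+_{\tau'}a_r,
\]
where $\tau'$ is uniform in $[0,1)$ conditionally on $\mathcal F_k$. For $0\le k\le T/b-2$ put
\[
B_k=\frac1b\int_{(k+1)b}^{(k+2)b}\Psi(gu^+_\tau a_r)\,dr,\qquad B_k'=\EE(B_k\mid\mathcal F_{k+3}).
\]
Then $|B_k'|\le1$ and $B_k-B_k'\ll n^De^{-b}\le1/n$. So our integral is $b\sum_kB_k'+O(b)$.

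Call $k$ \emph{low} if $\hgt(g_k)\le n$, \emph{high} if $\hgt(g_k)>e^{3b}$, and \emph{middle} otherwise. If $k$ is high, all points at which $\psi$ is evaluated in $B_k$ have height $\gg e^bQ^{-4}$, so $B_k'=0$.

Suppose that $k$ is low. For $i\ne j$ we have $\gamma_j\gamma_i^{-1}\in\mathcal M_\ell$ with $\ell\ge Q$. Hence $\psi(\gamma_i\,\cdot)\psi(\gamma_j\,\cdot)$ has mean $O(\ell^{-1}|\langle T_\ell\psi,\psi\rangle|)=O(Q^{-1/2})$. It has level $O(Q^8)$ and gradient $O(n^D)$. We apply Lemma \ref{horocycle} at $g_k$, with $b\le r\le 2b$, to these products and to each $\psi(\gamma_i\,\cdot)$. For $C_1$ large this gives
\[
\Big|\int_0^1\Psi(g_ku^+_{\tau'}a_r)\,d\tau'\Big|\le\frac1n,\qquad\int_0^1\Psi(g_ku^+_{\tau'}a_r)^2\,d\tau'\le\frac2m.
\]
Put $B_k''=B_k'$ if $k$ is low, and $B_k''=0$ otherwise. By Jensen's inequality and $e^x\le1+x+x^2$ for $|x|\le1$, we get $\EE(e^{\pm B_k''}\mid\mathcal F_k)\le1+3/m$. Since $B''_k$ is $\mathcal F_{k+3}$-measurable, the sum over one residue class modulo $3$ satisfies $\EE\exp(\pm\sum B_k'')\le e^{3n/m}\le e^{\Theta/2}$. Thus $|\sum_kB_k''|\le3\Theta$ outside a set of measure $6e^{-\Theta/2}$.

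It remains to count the middle indices. Call $k$ a \emph{jump} if $k$ is not high and $k+100$ is not low. Apply Lemma \ref{horocycle} with $N=1$ and $r=100b$ to a smooth majorant of $\{\hgt\ge n/3\}$. It shows that, conditionally on $\mathcal F_k$, the index $k$ is a jump with probability $O(1/n+e^{3b-5b})=O(1/n)$. So the number $J$ of jumps $k\le n$ in a residue class modulo $100$ satisfies $\EE e^J\ll1$. If $k<k'$ are consecutive middle indices in this class, then the last index of the class in $[k,k')$ that is not high is a jump. Hence, outside a set of measure $O(e^{-\Theta})$, there are at most $100(\Theta+1)$ middle indices. This proves the claim.
\end{proof}

\subsection{Functions with localized Casimir spectrum}
The next lemma is a version of the energy estimate for the Klein--Gordon equation along light rays.

\begin{lemma}\label{flux}
Let $\phi\in C_c^\infty(X)$ be real, and assume that
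\[
\int_0^1\big(|\phi|+|H\phi|+|U^-\phi|\big)(xu^+_\tau)\,d\tau\le\beta\qquad\text{for all }x\in X.
\]
Let $R\ge1$ and $\kappa=\pm R^2$. If $v$ is a smooth vector in $L^2(X)$ with
\[
\|v\|\le1,\qquad\|U^+v\|\le R,\qquad\|(U^-U^+-\kappa)v\|\le R,
\]
then $\int_X\phi|v|^2\ll\beta$. The same holds with the superscripts $+$ and $-$ interchanged.
\end{lemma}

\begin{proof}
Put $\phi_0=\int_0^1\varrho(u^+_\tau)\phi\,d\tau$ and $\Phi=\int_0^1(1-\tau)\varrho(u^+_\tau)\phi\,d\tau$. Both are bounded by $\beta$, and $\phi=\phi_0-U^+\Phi$. By \eqref{comm},
\[
U^-\Phi=\int_0^1(1-\tau)\varrho(u^+_\tau)(U^-+2\tau H-\tau^2U^+)\phi\,d\tau.
\]
We integrate the last term by parts. Since $\tau^2(1-\tau)$ vanishes at both endpoints, we find $U^-\Phi\ll\beta$. Now $v=\kappa^{-1}U^-U^+v+v'$ with $\|v'\|\le1/R$. Therefore
\begin{align*}
\int\phi|v|^2&=2\Re\int\Phi\,(U^+v)\,\overline v+O(\beta)=\frac1\kappa\int\Phi\,U^-\big(|U^+v|^2\big)+O(\beta)\\
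&=-\frac1\kappa\int(U^-\Phi)|U^+v|^2+O(\beta)\ll\beta.
\end{align*}
The other case is symmetric.
\end{proof}

We partition $\R$ into the intervals $[(R-1)^2,R^2)$ and $[-R^2,-(R-1)^2)$, $R=1,2,\dots$, and call these the \emph{windows} of \emph{size} $R$. Let $L^2_I\subset L^2(X)$ be the spectral subspace of $\Omega$ belonging to a window $I$. It is preserved by $\varrho$ and by the Hecke operators.

\begin{proposition}\label{window}
Let $\Theta\ge120\sqrt n\log n$ and $\Lambda=C_0\Theta\log n$. For every window $I$ and every smooth vector $v\in L^2_I$,
\[
\|1_{\mathcal B(4\Lambda)}v\|\ll ne^{-\Theta/6}\big(\|v\|+\|Hv\|+\|H^2v\|\big).
\]
\end{proposition}

\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For integers $0\le k\le n$ put
\[
\phi_k^+(g)=\sum_\Psi\chi\Big(\frac1\Lambda\int_0^{n-k}\!\Psi(ga_r)\,dr\Big),\quad\phi_k^-(g)=\sum_\Psi\chi\Big(\frac1\Lambda\int_0^k\Psi(ga_{-r})\,dr\Big).
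\]
The sums run over all choices of cosets and signs in a signed average, of which there are at most $(2Q^6)^m$. Right multiplication by $\Gamma$ permutes $\Gamma\backslash\mathcal M$, so $\phi_k^\pm\in C_c^\infty(X)$. We have $\phi_n^+=\phi_0^-=0$. Splitting the integral $S$ at time $k$ gives
\begin{equation}\label{split}
1_{\mathcal B(4\Lambda)}(x)\le\phi_k^+(xa_k)+\phi_k^-(xa_k).
\end{equation}
By \eqref{comm}, the derivatives $H$ and $U^\mp$ of the integrals in $\phi_k^\pm$ are $O(n^D)$. So by Proposition \ref{deviation}, $\phi_k^\pm$ satisfies the corresponding hypothesis of Lemma \ref{flux} with
\[
\beta\ll n^D(2Q^6)^me^{-\Theta/2}\le e^{-\Theta/3}.
\]

Normalize $\|v\|+\|Hv\|+\|H^2v\|=1$. Let $R$ be the size of $I$ and let $\kappa=\pm R^2$ be its outer endpoint. We decompose $v$ under the self-adjoint operator $\xi=-iU^+$. With $\eta=1-\chi$ and $\eta_k=\eta(\xi/(Re^k))$, put
\[
v_0=\eta_0v,\qquad v_k=(\eta_k-\eta_{k-1})v\quad(0<k<n),\qquad v_n=(1-\eta_{n-1})v.
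\]
For $h\in C_c^\infty(\R)$, the operator $h(\xi)$ is an integral of $\varrho(u^+_\tau)$ against a Schwartz function, and $[H,h(\xi)]=-\xi h'(\xi)$. Hence each $v_k$ is a smooth vector of $L^2_I$ with $\|H^iv_k\|\ll1$ for $i\le2$. By \eqref{casimir},
\[
\|(U^\mp U^\pm-\kappa)v_k\|\ll R.
\]
For $k<n$ we clearly have $\|U^+v_k\|\ll Re^k$. For $k>0$ the $\xi$-spectrum of $v_k$ lies in $|\xi|\ge Re^{k-1}$. The same is true of $U^-v_k$, because by \eqref{comm} the operator $h(\xi)U^-$ is a linear combination of $U^-h(\xi)$, $Hh'(\xi)$ and $U^+h''(\xi)$. Thus
\[
\|U^-v_k\|\le\frac{\|U^+U^-v_k\|}{Re^{k-1}}\ll Re^{-k}\qquad(k>0).
\]
By \eqref{comm}, Lemma \ref{flux} now applies to a constant multiple of $\varrho(a_{-k})v_k$, with $\phi_k^+$ if $k<n$ and with $\phi_k^-$ if $k>0$. With \eqref{split} this gives $\|1_{\mathcal B(4\Lambda)}v_k\|^2\ll e^{-\Theta/3}$. We finish by summing over $k$.
\end{proof}

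\section{Hecke inequalities}\label{sec:hecke}

\subsection{A set of primes}
By the Vinogradov--Korobov region we may assume that $V\le n^{3/4}$ in \eqref{zerofree}. We define
\[
\log P=\sqrt n+10V\log n,\qquad\lambda_p=p^{2it}+p^{-2it},
\]
and we let $\mathcal P$ be the set of primes $p\in[P,2P]$ with $|\lambda_p|\ge4/3$. The next lemma is our only use of \eqref{zerofree}.

\begin{lemma}\label{primes}
We have $\frac{\zeta'}{\zeta}(1+4it)\ll\log P$ and $|\mathcal P|\gg P/\log P$.
\end{lemma}

\begin{proof}
The partial fraction expansion \cite[Theorem 9.6(A)]{Ti} and \eqref{zerofree} give $\frac{\zeta'}{\zeta}(s)\ll Vn$ for $\Re(s)\ge1-1/(2V)$ and $|\Im(s)-4t|\le t/2$. Fix $w\in C_c^\infty([0,\infty))$, constant near $0$. Mellin inversion and a shift of contour give
\[
\sum_{p}\sum_{k\ge1}\frac{\log p}{p^{k(1+4it)}}\,w\Big(\frac{p^k}P\Big)=-w(0)\frac{\zeta'}\zeta(1+4it)+O(n^{-2}),
\]
since $V^2nP^{-1/(2V)}\le n^{-2}$. Taking $w(0)=1$ proves the first claim.

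Now take $w\ge0$ nonzero and supported in $[1,2]$. Since $\lambda_p^2=2+2\cos(4t\log p)$, the mean of $\lambda_p^2$ with weights $w(p/P)p^{-1}\log p$ is $2+o(1)$. The total weight is $\asymp1$. As $\lambda_p^2\le4$ and $(4/3)^2<2$, the second claim follows.
\end{proof}

We consider the operator
\[
\mathcal T=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}T_p,\qquad\|\mathcal T\|\le3P.
\]
Call a window $I$ \emph{exceptional} if the norm of $\mathcal T$ on $L^2_I$ exceeds $5/4$. On most of the continuous spectrum $\mathcal T$ is close to $1$, which is why we need primes with $|\lambda_p|>1$. The following is proved in the appendix.

\begin{proposition}\label{exceptional}
The number of exceptional windows of size at most $e^n$ is at most $\exp(O(\sqrt n\log n))$.
\end{proposition}

\subsection{The mass of the set of large deviations}

\begin{theorem}\label{general}
Let $f:X\to[0,\infty)$ be continuous, and assume that
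\begin{enumerate}
\item[(a)] $\int_{\hgt\le t}f^2\ll n$,
\item[(b)] $\mathcal Tf\ge\frac43f$,
\item[(c)] $f\le3T_qf+T_{q^2}f$ for every odd prime $q$.
\end{enumerate}
Then
\[
\frac1n\int_X|S|f^2\ll\log P\,(\log n)^2.
\]
\end{theorem}

\begin{proof}
Put $j=\lceil1000\log n\rceil$, $\Theta=C_2\log P\log n$ and $\Lambda=C_0\Theta\log n$, where $C_2\geq 120$ is a large constant. Note that $P^j=e^{o(n)}$. We first prove that
\begin{equation}\label{badmass}
\int_{\mathcal B(5\Lambda)}f^2\ll n^{-100}.
\end{equation}

Let $\mathcal O_\epsilon$ be the set of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ with $|a-1|,|c|,|d-1|,e^n|b|\le\epsilon$. Put $\mathcal O=\mathcal O_{1/10}$ and $\mathcal O'=\mathcal O_{2/5}$. Then $\mathcal O^{-1}=\mathcal O$, $\mathcal O\mathcal O\subset\mathcal O'$, and both sets have volume $\asymp e^{-n}$. Each $h\in\mathcal O$ is $u^-_\sigma a_ru^+_\tau$ with $|\sigma|,|r|,e^n|\tau|\le1$. Treating the three factors in turn, we find
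\[
S(xh)-S(x)\ll1+\int_0^\infty\min(1,n^De^{-r})\,dr\ll\log n.
\]
Hence $\mathcal B(5\Lambda)\mathcal O\subset\mathcal B(4\Lambda)$.

Let $\omega$ be a probability density supported in $\mathcal O$, proportional to a fixed smooth bump function of $(a,e^nb,c)$. Put $\mathcal S=\int\omega(h)\varrho(h)\,dh$. In these coordinates the right-invariant vector fields attached to $H$, $U^-$ and $e^{-n}U^+$ have uniformly smooth coefficients. So we have the operator bounds
\begin{equation}\label{smoothing}
\|\mathcal S\|\le1,\qquad\|H\mathcal S\|+\|H^2\mathcal S\|\ll1,\qquad\|\Omega\mathcal S\|\ll e^n.
\end{equation}

Define
\[
f_1(x)=\Big(\frac1{\vol(\mathcal O')}\int_{\mathcal O'}f(xh)^2\,dh\Big)^{1/2}.
\]
By (b) and Minkowski's inequality, $\mathcal Tf_1\ge\frac43f_1$. For $h'\in\mathcal O$ we have $\mathcal O\subset h'\mathcal O'$. So the mean of $f(xh)^2$ over $h\in\mathcal O$ is $\ll\inf_{h'\in\mathcal O}f_1(xh')^2\le(\mathcal Sf_1(x))^2$. We integrate this over $\mathcal B(4\Lambda)$, and use that $\mathcal S$ and $\mathcal T$ preserve positivity. This gives
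\begin{equation}\label{amplified}
\|1_{\mathcal B(5\Lambda)}f\|\ll\|1_{\mathcal B(4\Lambda)}\mathcal Sf_1\|\le(3/4)^j\|1_{\mathcal B(4\Lambda)}\mathcal S\mathcal T^jf_1\|.
\end{equation}
The right side involves $f_1$ only at heights $O(n^De^nQ^4(2P)^{2j})$, which are below $\sqrt t$. We may therefore replace $f_1$ by $f_2=f_11_{\hgt\le\sqrt t}$. By (a), $\|f_2\|^2\ll n$.

We split $f_2$ according to the windows, and bound the contribution of each part to the last norm in \eqref{amplified}.
\begin{itemize}
\item The nonexceptional windows of size at most $e^n$ together contribute at most $(5/4)^j\|f_2\|$.
\item On the windows of size greater than $e^n$ we have $|\Omega|\gg e^{2n}$. By \eqref{smoothing} they together contribute $O(e^{-n}(3P)^j\|f_2\|)$.
\item Each remaining window contributes $O(ne^{-\Theta/6}(3P)^j\|f_2\|)$, by Proposition \ref{window} and \eqref{smoothing}.
\end{itemize}
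With Proposition \ref{exceptional} we obtain
\[
\|1_{\mathcal B(5\Lambda)}f\|\ll\sqrt n\Big((15/16)^j+(3P)^je^{-n}+(3P)^je^{O(\sqrt n\log n)-\Theta/6}\Big).
\]
Here $(15/16)^j\le n^{-64}$, and the other two terms are smaller once $C_2$ is large. This proves \eqref{badmass}.

Now let $\mathcal A=\{|S|>5\Lambda\}$. By (c) and Cauchy--Schwarz,
\[
f(g)^2\ll\sum_{\gamma\in\Gamma\backslash(\mathcal M_q\cup\mathcal M_{q^2})}f(\gamma g)^2.
\]
We sum over the primes $q\in[Q,2Q]$, integrate over $\mathcal A$, and use the symmetry of the Hecke operators:
\[
\frac Q{\log Q}\int_{\mathcal A}f^2\ll\int_Xf(g)^2\sum_{\gamma\in\Gamma\backslash\mathcal M}1_{\mathcal A}(\gamma g)\,dg.
\]
The inner sum vanishes for $\hgt(g)>t$, is less than $m$ outside $\mathcal B(5\Lambda)$, and never exceeds $Q^6=n^{18}$. By (a) and \eqref{badmass} the right side is $O(mn)$, so $\int_{\mathcal A}f^2\ll1$. Since $|S|\le n$ and $S$ vanishes for $\hgt>t$, we conclude that $\int|S|f^2\ll n\Lambda+n$.
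\end{proof}

\section{Eisenstein series}\label{sec:eisenstein}

In this section $s=1/2+it$. We take the Fourier expansion and the scattering matrix of $E$ from \cite[Section 3]{PRR}.

\subsection{Hecke relations}
The series $E$ is an eigenfunction of Shimura's Hecke operators \cite{Sh}. We need this in the following explicit form, where $\varepsilon_p=1$ or $i$ according as $p\equiv1$ or $3\pmod 4$.

\begin{lemma}
For every odd prime $p$,
\begin{equation}\label{hecke}
p\lambda_pE(z)=E(p^2z)+\varepsilon_p^{-1}\sum_{h=1}^{p-1}\Big(\frac hp\Big)E\Big(z+\frac hp\Big)+\sum_{b=0}^{p^2-1}E\Big(\frac{z+b}{p^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The identity holds for $y^s$ and $y^{1-s}$. For $\nu\ne0$, the coefficient $\phi_\nu$ of $W_{\mathrm{sgn}(\nu)/4,it}(4\pi|\nu|y)e(\nu x)$ is $|\nu|^{s-1}L^*(2s-1/2,\nu,1)$, in the notation of \cite{PRR}, times a factor invariant under $\nu\mapsto p^2\nu$. If $p^2\nmid\nu$, the definition of the correction polynomial in $L^*$ gives
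\[
\sum_{k\ge0}p^k\phi_{p^{2k}\nu}\,x^k=\phi_\nu\,\frac{1-(\frac\nu p)p^{-1/2}x}{1-\lambda_px+x^2}.
\]
Hence $\lambda_p\phi_\nu=p\phi_{p^2\nu}+(\frac\nu p)p^{-1/2}\phi_\nu+p^{-1}\phi_{\nu/p^2}$ for all $\nu\ne0$, where the last term is absent if $p^2\nmid \nu$. By the evaluation of the quadratic Gauss sum, this is \eqref{hecke}.
\end{proof}

The $p^2+p$ upper triangular matrices in \eqref{hecke} represent $\Gamma\backslash\mathcal M_p$.

\subsection{The total mass}
For $Y\ge1$ the region $\hgt>Y$ consists of three cusp neighborhoods, of widths $1$, $4$ and $1$. Let $\mathcal N(Y)$ be the integral over this region of the squared modulus of $E$ minus its constant terms. The constant terms are $O(\hgt^{1/2})$. So the Maa{\ss}--Selberg relation \cite[Lemma 11.2]{Ro} gives
\[
\int_{\hgt\le Y}|E|^2d\mu+\mathcal N(Y)=-\sum_{j=1}^2\phi_{1j}'(s)\overline{\phi_{1j}(s)}+O(\log2Y),
\]
where $(\phi_{ij})$ is the scattering matrix, which is unitary. Each $\phi_{1j}(s)$ is $\zeta^*(3-4s)/\zeta^*(4s-1)$ times a factor that is bounded on the critical line together with its derivative. Here $\zeta^*$ is the completed zeta function. By Stirling's formula, the first term on the right is $4\log t+8\Re\frac{\zeta'}\zeta(1+4it)+O(1)$. Lemma \ref{primes} now yields
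\begin{equation}\label{MS}
\int_{\hgt\le Y}|E|^2d\mu+\mathcal N(Y)=4\log t+O(\log P+\log Y).
\end{equation}

\begin{lemma}\label{cusp}
We have $\mathcal N(n^{10})\ll1$.
\end{lemma}

\begin{proof}
Let $\sigma\in\SL_2(\Z)$ map $\infty$ to one of the cusps, and let $E^\sigma$ be the weight $1/2$ translate of $E$ by $\sigma$. It has period $4$, so $E^\sigma(z)=\sum_{\nu\in\frac14\Z}c_\nu(y)e(\nu x)$. Put
\[
M_\nu(Y)=\int_Y^\infty|c_\nu(y)|^2\frac{dy}{y^2}.
\]
By \eqref{MS}, $\sum_{\nu\ne0}M_\nu(1)\ll n$. We must bound $\sum_{\nu\ne0}M_\nu(Y)$ for $Y=n^{10}$.

We have $c_\nu''=(4\pi^2\nu^2-\pi\nu/y-(1/4+t^2)/y^2)c_\nu$. If $|\nu|>t$, the coefficient is positive for $y\ge1$. There $|c_\nu|^2$ is convex and tends to $0$, so it decreases. Thus $M_\nu(Y)\le M_\nu(1)/Y$, and these $\nu$ contribute $O(1)$.

Let $q\le Y^{1/4}$ be an odd prime. The matrices of determinant $1$ that act by $q^2z$, $z+4h/q$ $(0<h<q)$ and $(z+4b)/q^2$ $(0\le b<q^2)$ are congruent to $\pm I$ modulo $4$. They are pairwise inequivalent under $\SL_2(\Z)$. So their conjugates by $\sigma$ represent $\Gamma\backslash\mathcal M_q$. By \eqref{hecke} and the automorphy of $E$, the function $q\lambda_qE^\sigma(z)$ is therefore a sum of the values of $E^\sigma$ at these $q^2+q$ points, with constant coefficients of modulus $1$. Comparing the coefficients of $e(q^2\nu x)$, we find
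\[
q^{-1}|c_\nu(q^2y)|\le3|c_{q^2\nu}(y)|+q|c_{q^4\nu}(y/q^2)|.
\]
We square and integrate over $y>Y/q^2$, which gives
\[
M_\nu(Y)\le18\big(M_{q^2\nu}(1)+M_{q^4\nu}(1)\big).
\]
Now sum over $q$ and over $0<|\nu|\le t$. An index $\nu'$ occurs $O(n)$ times on the right, as $q$ must divide $4\nu'$ and $|\nu'|\le tY$. There are more than $Y^{1/5}=n^2$ primes $q$. Hence $\sum_{0<|\nu|\le t}M_\nu(Y)\ll1$.
\end{proof}

\subsection{The microlocal lift}

\begin{proposition}\label{lift}
There is a function $f$ satisfying the hypotheses of Theorem \ref{general} such that
\[
\frac1{\vol(\GH)}\int_{\GH}\psi|E|^2d\mu=\frac1n\int_XSf^2+O(1).
\]
\end{proposition}

\begin{proof}
Put $B=(U^++U^-)/2$ and $W=(U^+-U^-)/2$, so that $\Omega=H^2+B^2-W^2$. The raising and lowering operators are $\mathsf R=-H+iB$ and $\mathsf L=-H-iB$. In Iwasawa coordinates, $e_0=E(z)e^{i\theta/2}$ is a function on the double cover of $G$, and $\Omega e_0=s(s-1)e_0$. There are functions $e_l$ of weight $1/2+2l$, $l\in\Z$, with
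\begin{equation}\label{ladder}
\mathsf Re_l=d_le_{l+1},\qquad\mathsf Le_{l+1}=-\overline{d_l}\,e_l,\qquad d_l=s+\tfrac14+l.
\end{equation}
They all transform by the same unitary character of the preimage of $\Gamma$, and $e_l\ll_{l,t}\hgt^{1/2}$. We set
\[
N=\lfloor\sqrt t\rfloor,\qquad F=N^{-1/2}\sum_{0\le l<N}e_l,\qquad f=|F|.
\]

Let $w=\min(1,t/\hgt)$, and let $\|\cdot\|_w$ be the $L^2$ norm with weight $w$. The $e_l$ are orthogonal for this norm. A dyadic decomposition and \eqref{MS} give $\|e_0\|_w^2\ll n$. For $\chi=w$ or $\chi=\psi$, the integral of $\mathsf R(\chi e_l\overline{e_{l+1}})$ vanishes, so
\[
d_l\int_X\chi\big(|e_{l+1}|^2-|e_l|^2\big)=-\int_X(\mathsf R\chi)\,e_l\overline{e_{l+1}}.
\]
Since $|\mathsf Rw|\ll w$, we get $\|e_{l+1}\|_w=(1+O(1/t))\|e_l\|_w$. Thus $\|e_l\|_w^2\ll n$ for $|l|\le N$, and $\|F\|_w^2\ll n$. This proves (a). Taking $\chi=\psi$ and using the orthogonality of different weights gives
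\begin{equation}\label{project}
\int_X\psi f^2=\int_X\psi|e_0|^2+O(Nn^{D+1}/t).
\end{equation}

By \eqref{ladder},
\[
\|(\mathsf R-it)F\|_w^2+\|(\mathsf L-it)F\|_w^2+\|WF\|_w^2\ll(N^2+t^2/N)n\ll t^{3/2}n.
\]
The same bound follows for $(H+it)F$ and $BF$. Let $\phi\in C_c^\infty(X)$ be real and supported in $\hgt\le t$. We integrate by parts in $\Im\int\phi(\Omega F)\overline F=0$ and find
\[
\int_X\Big(H\phi\,\Im(\overline FHF)+B\phi\,\Im(\overline FBF)-W\phi\,\Im(\overline FWF)\Big)=0.
\]
Hence $\int(H\phi)f^2\ll t^{-1/4}n\|\nabla\phi\|_\infty$. For $\phi=\varrho(a_r)\psi$ with $0\le r\le n$ we have $\|\nabla\phi\|_\infty\ll t^{1/10}n^D$. So $\int(\varrho(a_r)\psi)f^2$ varies by $O(t^{-1/10})$ in this range of $r$. With \eqref{project} this proves the stated formula.

The operators $\mathsf R$ and $\mathsf L$ commute with left translations. So \eqref{hecke} holds for $F$, as a function of $z$ for each fixed $\theta$. It follows that $|\lambda_p|f\le T_pf$, which gives (b).

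For (c) we apply \eqref{hecke} twice. This writes $q^2\lambda_q^2F$ as a sum of $(q^2+q)^2$ translates of $F$ with coefficients of modulus $1$. Exactly $q^2+q$ of the matrices lie in $\Gamma$. They are integer translations, and their coefficients are all $1$, because $\varepsilon_q^{-2}(\frac{-1}q)=1$. We bound the other terms in absolute value and use \eqref{Tsquare}. This gives
\[
(1+1/q)f\le\lambda_q^2f+T_{q^2}f+T_qf\le3T_qf+T_{q^2}f.\qedhere
\]
\end{proof}

\section{The rate of equidistribution}\label{sec:limits}

\begin{proof}[Proof of Theorem \ref{uniform}]
If $\psi$ satisfies \eqref{admissible}, then Theorem \ref{general} and Proposition \ref{lift} give
\begin{equation}\label{meanzero}
\int_{\GH}\psi|E|^2d\mu\ll\log P\,(\log n)^2.
\end{equation}
Now let $\psi$ be as in Theorem \ref{uniform}. Choose a smooth $\chi:\GH\to[0,1]$ with bounded gradient, equal to $1$ for $\hgt\le n^{10}$ and to $0$ for $\hgt\ge2n^{10}$. By \eqref{MS} and Lemma \ref{cusp},
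\[
\int\chi|E|^2d\mu=4\log t+O(\log P),\qquad\text{while}\qquad\int\chi\,d\mu=\vol(\GH)+O(n^{-10}).
\]
Put $c=\int\psi\,d\mu/\int\chi\,d\mu$. Then $(\psi-c\chi)/3$ satisfies \eqref{admissible} with $D+11$ in place of $D$. We apply \eqref{meanzero} to it and recall that $\log P=\sqrt n+10V\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose smooth functions $0\le\psi_-\le1_A\le\psi_+\le1$, supported in a fixed compact set, with $|\nabla\psi_\pm|\ll\log t$ and $\int(\psi_+-\psi_-)d\mu\ll_A1/\log t$. We apply Theorem \ref{uniform} to both, with $D=2$ and, by \cite{OAI}, with $V=8$. These choices are uniform for balls in a fixed compact set, which also proves Remark \ref{balls}.
\end{proof}

\section{Appendix: The number of exceptional windows}

Here we prove Proposition \ref{exceptional}. The space $L^2(X)$ is the sum of the constants, the continuous spectrum and the cuspidal spectrum. The constants account for one window. With a large absolute constant $C_3$, put
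\[
k=\lceil C_3n/\log P\rceil\ll\sqrt n,\qquad M=(2P)^k,\qquad K=(4kP/|\mathcal P|)^k.
\]
Then $e^{C_3n}\le M\le e^{O(n)}$. By Lemma \ref{primes}, $K=\exp(O(\sqrt n\log n))$.

\subsection{The continuous spectrum}
At level $4$ with trivial character, all Eisenstein series are induced from unramified characters. On those with Casimir eigenvalue $-1/4-r^2$, the operator $T_p$ acts by $1-1/p+p^{2ir}+p^{-2ir}$. So a window that is exceptional because of the continuous spectrum contains a parameter $r\geq 0$ with $|\sum_{p\in\mathcal P}p^{2ir}|\ge|\mathcal P|/8$.

If there are $J$ such windows of size at most $e^n$, we get $\gg J$ such points $r\le e^n$ at mutual distance at least $1$. We apply the discrete mean value theorem \cite[Theorem 9.4]{IK} to the $k$-th power of the sum. It gives
\[
J(|\mathcal P|/8)^{2k}\ll M(\log M)\,k!\,|\mathcal P|^k.
\]
Hence $J\ll n\,32^kK$, as required.

\subsection{The cuspidal spectrum}
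Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2$ of conductor dividing $4$, holomorphic or not, whose Casimir eigenvalue lies in a window of size at most $e^n$. On $\pi$ the operator $T_p$ acts by $a_\pi(p)-1/p$, where $a_\pi(p)=\lambda_\pi(p^2)$ is real. We extend $a_\pi$ multiplicatively to odd squarefree integers, and write $\sum^\flat$ for sums over these.

The representation $\pi$ is not dihedral. Otherwise its conductor would force it to come from an unramified character of $\Q(i)$, and its central character would be ramified at $2$. So $\sym^2\pi$ is cuspidal and self-dual \cite{GJ}. It has analytic conductor $e^{O(n)}$, and it determines the Casimir eigenvalue of $\pi$. The Satake parameters of $\pi$ at $p$ have modulus at most $p^{7/64}$ \cite[Appendix 2]{Kim}.

\begin{lemma}\label{RS}
Let $\pi,\pi'$ be as above, in different windows. There is an absolute constant $C_4$, independent of $C_3$, such that
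\[
\sideset{}{^\flat}\sum_\ell a_\pi(\ell)a_{\pi'}(\ell)e^{-\ell/M}\ll e^{C_4n}M^{31/32},\qquad\sideset{}{^\flat}\sum_\ell a_\pi(\ell)^2e^{-\ell/M}\ll Me^{O(\sqrt n)}.
\]
\end{lemma}

\begin{proof}
The series $\sum^\flat a_\pi(\ell)a_{\pi'}(\ell)\ell^{-s}$ is $L(s,\sym^2\pi\times\sym^2\pi')$ times an Euler product with factors $1+O(p^{7/8-2\Re(s)})$ at odd $p$. This product is holomorphic and bounded for $\Re(s)\ge31/32$. The $L$-function is entire, and by the convexity bound it is $(e^n(1+|s|))^{O(1)}$ there. Mellin inversion gives the first estimate.

Since $e^{-x}\ll x^{-1-1/n}$ and $M^{1/n}\ll1$, the second sum is
\[
\ll M\exp\Big(\sum_{p>2}a_\pi(p)^2p^{-1-1/n}\Big).
\]
We control this with the fourth symmetric power, as is also done in \cite{Hu,Ze}. From $a_\pi(p)^2=1+a_\pi(p)+\lambda_\pi(p^4)$ we get $a_\pi(p)^2\ll1+|\lambda_\pi(p^4)|$. By \cite{Kim,KS}, $\sym^4\pi$ is an isobaric sum of unitary cuspidal representations $\Pi$. Their analytic conductors $C(\Pi)$ are $e^{O(n)}$. Each satisfies
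\[
\sum_{p>2}|\lambda_\Pi(p)|^2p^{-1-\delta}\log p\ll\delta^{-1}+\log C(\Pi),\qquad 0<\delta\le1,
\]
by the standard bound for $-\frac{L'}{L}(1+\delta,\Pi\times\tilde\Pi)$; see \cite[Lemma 2.3 and its proof]{ST}. We take $\delta=1/n$. Since $\sum_p1/(p\log p)$ converges, Cauchy--Schwarz gives $\sum_{p>2}|\lambda_\pi(p^4)|p^{-1-1/n}\ll\sqrt n$. The second estimate follows.
\end{proof}

Suppose that $J$ windows of size at most $e^n$ are exceptional because of cusp forms. From each we choose one $\pi$ with $|\sum_{p\in\mathcal P}a_\pi(p)|\ge|\mathcal P|$.

Assign each prime of $\mathcal P$ independently and uniformly to one of $k$ classes. For a given $\pi$, the sum of $a_\pi(p)$ over a class has mean of modulus at least $|\mathcal P|/k$, and variance $O(P^{7/16}|\mathcal P|)$. By Chebyshev's inequality, all $k$ sums have modulus at least $|\mathcal P|/(2k)$ with probability $1-O(k^3P^{7/16}/|\mathcal P|)\ge1/2$. So there is one partition for which this holds for $J'\ge J/2$ of the chosen representations.

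Let $\mathcal L$ be the set of products of one prime from each class. Its elements are odd, squarefree and at most $M$. For each of the $J'$ representations there is a sign $\epsilon_\pi$ with
\[
\epsilon_\pi\sum_{\ell\in\mathcal L}a_\pi(\ell)\ge\Big(\frac{|\mathcal P|}{2k}\Big)^k=\frac MK.
\]
We sum over $\pi$, and apply Cauchy--Schwarz and Lemma \ref{RS}:
\[
\frac{J'^2M}{K^2}\ll\sideset{}{^\flat}\sum_\ell\Big|\sum_\pi\epsilon_\pi a_\pi(\ell)\Big|^2e^{-\ell/M}\ll J'Me^{O(\sqrt n)}+J'^2e^{C_4n}M^{31/32}.
\]
Take $C_3=32(C_4+1)$. Since $K=e^{o(n)}$, the last term can be absorbed into the left side. Hence $J\ll K^2e^{O(\sqrt n)}$. This completes the proof of Proposition \ref{exceptional}. \qed

\end{document}
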